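\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theoremintro}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bdy}{\partial^\circ\!\operatorname{Nef}(X)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sign}{sign}

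\title[Canonical currents, heights, and unbounded potentials]
{Canonical currents and heights for all projective K3 surfaces, and nef classes without bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the canonical currents and heights of Filip and Tosatti on every projective K3 surface, and on projective hyperk\"ahler manifolds with $b_2\geq5$.
In particular, every nef real divisor class contains a closed positive current with continuous potentials.
For transcendental classes this fails: we disprove the conjecture that nef classes on Calabi--Yau manifolds admit bounded potentials, already on projective K3 surfaces.
The failure is generic in the sense of Baire, whereas almost every isotropic class on almost every K3 surface has continuous potentials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

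\section{Introduction}

A nef class on a compact K\"ahler manifold is represented by a closed positive current, whose potentials may be singular.
On a K3 surface the delicate classes are the irrational ones of self-intersection zero \cite{FT18}.
Filip and Tosatti \cite{FT} reached them using automorphisms.
For a projective K3 surface of Picard rank at least $3$ with no $(-2)$-curves, they attached a current with continuous potentials, and a height function, to each point of a blown-up boundary of the ample cone.

We remove both hypotheses and extend the construction to higher dimensions.
We then turn to classes outside the span of divisors, where the existence of bounded potentials turns out to be a problem of small denominators.

\subsection{Main results}

In the first two theorems, $X$ is any projective K3 surface, or a projective hyperk\"ahler manifold with $b_2\geq5$ (see \S\ref{ssec:assumptions}).
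A nonzero class is \emph{null} if its square vanishes, and \emph{irrational} if its ray contains no integral vector.
The space $\bdy$, defined in \S\ref{ssec:boundary}, is the set of null nef classes in $\NS(X)_\R$, blown up along the rational rays.
Let $\cZ(X)$ be the space of closed real $(1,1)$-currents with continuous potentials and class in $\NS(X)_\R$.

\begin{theoremintro}[Canonical currents]\label{thm:currents}
There is a map $\eta\colon\bdy\to\cZ(X)$ such that $\eta(p)$ is a positive current in the class of $p$.
It commutes with $\Aut(X)$ and with scaling, and is continuous for the uniform norm on potentials.
If $\alpha$ is irrational, then $\eta(\alpha)$ is the only closed positive current in $\alpha$.
\end{theoremintro}

\begin{theoremintro}[Canonical heights]\label{thm:heights}
Suppose $X$ is defined over $\Qbar$.
To each $p\in\bdy$ one can attach a Weil height $h^{can}_p\colon X(\Qbar)\to\R_{\geq0}$ for the class of $p$, compatibly with $\Aut(X)$ and with scaling.
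The dependence on $p$ is continuous, uniformly on $X(\Qbar)$.
\end{theoremintro}

\noindent Both are proved in Theorem~\ref{thm:family}.
Uniformity in Theorem~\ref{thm:heights} means that $h^{can}_p$, minus a choice of heights linear in the class, varies continuously in the supremum norm.

\subsubsection*{Uniqueness}
At the points lying over rational rays, both maps are given by an explicit limit along parabolic automorphisms.
As soon as $\bdy$ contains one irrational class, they are the only continuous, homogeneous and equivariant lifts of the class map.

\subsubsection*{Transcendental classes}
One motivation for \cite{FT} was the following.

\begin{conjecture}[{Tosatti \cite[Conj.~3.7]{Tos}}]
On a compact Calabi--Yau manifold, each nef $(1,1)$-class has a closed positive representative with bounded potentials.
\end{conjecture}

Let $(X_t)_{t\in S}$ be the family over a small ball in the Kuranishi space of a K3 surface, or of a polarized K3 surface.
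Fix K\"ahler classes $\kappa_t$ of square $1$, depending smoothly on $t$, and consider the $18$-dimensional spheres
\[
\Sigma_t=\{\alpha\in H^{1,1}(X_t,\R):\alpha^2=0,\ \alpha\cdot\kappa_t=1\}.
\]

\begin{theoremintro}[Unbounded potentials]\label{thm:counter}
For $t$ in a dense $G_\delta$ subset of $S$, every class in $\Sigma_t$ is nef, but those containing a closed positive current with potentials in $W^{1,2}$ form a meager subset of measure zero.
In particular the Conjecture is false, even for projective K3 surfaces.
\end{theoremintro}

\noindent The last sentence follows because bounded plurisubharmonic functions are locally in $W^{1,2}$.
See \S\ref{sec:counter} for the proof.

In the sense of measure on $S$, the opposite happens.
Let $X$ be any K3 surface, with holomorphic $2$-form $\Omega$ and a norm on $H^2(X,\R)$, and put
\[
\Delta=\{v\in H^2(X,\Z)\setminus0: v^2=0\text{ or }v^2=-2\}.
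\]
Call a null $(1,1)$-class $\alpha$ \emph{$\varepsilon$-Diophantine} if the function
\begin{equation}\label{eqn:dioph}
v\longmapsto\|v\|\,|v\cdot\alpha|+\|v\|^{\varepsilon}\,|v\cdot\Omega|
\end{equation}
does not vanish on $\Delta$ and tends to infinity as $\|v\|\to\infty$ in $\Delta$.

\begin{theoremintro}[Diophantine classes]\label{thm:dioph}
There is an absolute constant $\varepsilon_0>0$ such that, on any K3 surface, every nef $\varepsilon_0$-Diophantine class contains a closed positive current with continuous potentials.
For almost every $t\in S$, almost every class in $\Sigma_t$ is nef and $\varepsilon_0$-Diophantine.
\end{theoremintro}

\noindent The proof, in \S\ref{sec:dioph}, rests on polynomial bounds for the diameter and curvature of a Ricci-flat K3 metric in terms of its periods (Theorem~\ref{thm:effective}).
We do not obtain an exact arithmetic criterion separating Theorems~\ref{thm:counter} and~\ref{thm:dioph}.

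\subsection{Applications of the main results}

Theorem~\ref{thm:counter} shows that the next statement cannot be extended from $\NS(X)_\R$ to $H^{1,1}(X,\R)$.

\begin{theoremintro}[Nef divisors and Ricci-flat metrics]\label{thm:ricci}
Let $X$ be as in Theorem~\ref{thm:currents}.
\begin{enumerate}
\item Every nef class in $\NS(X)_\R$ contains a closed positive current with continuous potentials.
If $X$ is defined over $\Qbar$, it also has a non-negative Weil height.
\item Let $\omega(\kappa)$ be the Ricci-flat metric in an ample class $\kappa$.
Its potentials, relative to smooth forms depending linearly on $\kappa$, have oscillation at most $C\|\kappa\|$ on the entire ample cone.
\item If $\kappa$ tends to an irrational null class $\alpha$, in any manner, then $\omega(\kappa)\to\eta(\alpha)$ with uniform convergence of potentials.
\end{enumerate}
\end{theoremintro}

\noindent See \S\ref{ssec:ricci}.
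Part (3) was left open in \cite{FT} even under the hypotheses made there.

\subsection{Context and related works}

\subsubsection*{Relation to the work of Filip--Tosatti}
For one hyperbolic automorphism, the currents and heights are due to Cantat \cite{Can} and Silverman \cite{Sil}.
Cantat and Dujardin \cite{CD} treated limit classes of random walks.
The blown-up boundary, the pairing at its rational points, and the plan of summing errors along a word in generators and parabolic elements all come from \cite{FT}, where the extension to all projective K3 surfaces is anticipated.
We replace the preferred currents and heights used there by a uniform ergodic theorem, which is insensitive to singular fibers and to dimension.
It refines a telescoping argument that \cite{FT} adapt from Tate.

\subsubsection*{Relation to the work of Cao}
Cao \cite{Cao} proved that the limit current of a parabolic automorphism of an elliptic K3 surface has continuous potentials for arbitrary singular fibers.
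He also showed that they need not be H\"older, so Theorem~\ref{thm:currents} cannot be improved to H\"older regularity.
His continuity statement is recovered in \S\ref{sec:fibrations} by a different method.

\subsubsection*{Rigid classes}
The proof that $\eta(\alpha)$ is the only positive current in its class is the argument of Sibony and Verbitsky, see \cite{FT,SSV}.
Fu and Ouyang \cite{FO} obtained uniqueness and bounded potentials on certain faces of the nef cone in the presence of $(-2)$-curves, when automorphisms act on the face as a uniform lattice.
They also found an irrational null nef class containing several positive currents.
This disproves conjectures of Tosatti on uniqueness and collapsing, which are different from the one above.

\subsubsection*{Other ingredients}
Section~\ref{sec:cone} is a form of the geometrical finiteness of $\Aut(X)$, for which see Kikuta \cite{Kik}.
The category argument in \S\ref{sec:counter} follows the pattern of Cremer's non-linearizable fixed points.
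For the qualitative theory of collapsing K3 metrics, in the background of \S\ref{sec:dioph}, see Sun and Zhang \cite{SZ}.

\subsection{Assumptions}\label{ssec:assumptions}

In \S\S\ref{sec:cone}--\ref{sec:construction}, $X$ is a projective K3 surface or a projective irreducible hyperk\"ahler manifold with $b_2\geq5$.
We use three known results.
\begin{enumerate}
\item[(A)] There is a cone $\Pi$, spanned by finitely many integral nef classes, whose $\Aut(X)$-translates cover the ample cone.
This is due to Sterk \cite{Ste} for K3 surfaces, and to Amerik--Verbitsky \cite{AV} and Markman--Yoshioka \cite{MY} in general.
\item[(B)] Every nef line bundle is semiample.
For K3 surfaces see \cite[Ch.~2]{Huy}.
In higher dimensions the null case is the hyperk\"ahler SYZ conjecture, proved in the recent preprints of Engel--Mauri \cite[Thm.~1.1]{EM} and OpenAI \cite{OAI}.
\item[(C)] An automorphism preserving a Lagrangian fibration (for K3 surfaces, a genus one fibration) has finite order on the base \cite{LB}, \cite[Thm.~B]{AC}.
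\end{enumerate}
Our results for K3 surfaces do not depend on \cite{EM,OAI}.

\section{Geometry of the nef cone}\label{sec:cone}

\subsubsection*{Outline of section}
In \S\ref{ssec:reduction} we use automorphisms to shrink classes near the null cone, first at irrational and then at rational points.
Compactness combines the two cases in Proposition~\ref{prop:descent}.
The boundary is defined in \S\ref{ssec:boundary}.

\subsection{Reduction of classes}\label{ssec:reduction}

\subsubsection{Setup}
Let $N=\NS(X)_\R$ with its Beauville--Bogomolov form, which has Lorentzian signature and is integral on $\NS(X)$.
The group $\Gamma=\Aut(X)$ acts by pushforward, with finite kernel and discrete image.
Fix a norm on $N$ and a primitive ample class $H$.
The \emph{mass} $M(\alpha)=H\cdot\alpha$ is comparable to $\|\alpha\|$ on the nef cone.

Let $v_1,\dots,v_r$ be distinct primitive generators of $\Pi$.
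Enlarging $\Pi$, we assume $v_1=H$.
Put $C_0=\max v_i\cdot v_j$.
Since $M(\gamma v_i)\geq1$ for all $\gamma\in\Gamma$, we have
\begin{equation}\label{eqn:reduced}
M(\kappa')\leq C\,M(\gamma\kappa')\qquad\text{for }\kappa'\in\Pi,\ \gamma\in\Gamma.
\end{equation}

\begin{lemma}[Irrational and big classes]\label{lem:irrational}
\leavevmode
\begin{enumerate}
\item Let $\alpha$ be an irrational null nef class.
If $\gamma_n\kappa_n'\to\alpha$ with $\gamma_n\in\Gamma$ and $\kappa'_n\in\Pi$, then $\kappa'_n\to0$.
Moreover $\inf_{\gamma\in\Gamma}M(\gamma\alpha)=0$.
\item Every nef class with $\alpha^2>0$ lies in $\Gamma\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\kappa_n'=\sum_i c_{n,i}v_i$ with $c_{n,i}\geq0$.
The nef classes $c_{n,i}\gamma_nv_i$ are bounded.
Their limit points are multiples of $\alpha$, because null rays are extremal in the closed positive cone.
If $c_{n,i}\geq c>0$ along a subsequence, then the integral classes $\gamma_nv_i$ take finitely many values along it, and $\alpha$ is proportional to one of them.
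This is excluded, so $\kappa_n'\to0$.
Taking $\gamma_n\kappa_n'=\alpha+H/n$ gives $M(\gamma_n^{-1}\alpha)\leq M(\kappa_n')\to0$.

(2) Again write $\alpha+H/n=\gamma_n\kappa_n'$.
By \eqref{eqn:reduced}, both $\kappa'_n$ and $\gamma_n\kappa_n'$ stay in a compact subset of the open positive cone.
The action there is proper, so $\gamma_n$ takes finitely many values, and $\alpha\in\gamma\Pi$ for one of them.
\end{proof}

\subsubsection{Cusps}
A \emph{cusp} is a primitive integral null nef class $F$.
By (B) it defines a fibration $\pi\colon X\to B$ with connected fibers.
Identify $F^\perp/\R F$ with $F^\perp\cap H^\perp$, and put $|u|^2=-u^2$ there.
The stabilizer $\Gamma_F$ acts on this definite space through a finite group.
Elements acting trivially on it act on $N$ as transvections
\begin{equation}\label{eqn:transvection}
g_u\beta=\beta+(\beta\cdot F)\,u+\Big(\tfrac12(\beta\cdot F)|u|^2-\beta\cdot u\Big)F,
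\end{equation}
with $u$ in a discrete group of rational vectors.
So $\Gamma_F$ is virtually free abelian.
By (C) it has a finite-index subgroup $\{g_u:u\in L_F\}\cong L_F$ which acts trivially on $B$ and by \eqref{eqn:transvection} on $N$.
Here $L_F$ is a lattice in a rational subspace $V_F\subset F^\perp/\R F$, and $V_F$ does not depend on choices.
The operator norm of $g_u$ on $N$ is comparable to $1+|u|^2$.

\begin{lemma}[Reduction at a cusp]\label{lem:cusp}
Every cusp $F$ is a $\Gamma$-translate of some $v_i$.
Every nef class $\alpha$ with $b:=\alpha\cdot F>0$ and $\alpha^2\leq C_0b^2$ can be written as $\alpha=g_u\beta$ with $u\in L_F$ and $\|\beta\|\leq Cb$.
Then
\begin{equation}\label{eqn:cusp}
\alpha=\tfrac12b|u|^2F+O\big(b(1+|u|)\big),\qquad
\alpha\equiv bu+O(b)\bmod\R F,
\end{equation}
and $b(1+|u|^2)\leq CM(\alpha)$.
The constants depend only on $F$.
\end{lemma}

\begin{proof}
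First let $\alpha$ be any ample class with $\alpha\cdot F=1$.
Write $\alpha+C_0F=\gamma\sum c_iv_i$ with $c_i\geq0$.
The product $\gamma v_i\cdot F$ is a positive integer unless $\gamma v_i=F$.
Hence the coefficients $c_i$ with $\gamma v_i\neq F$ have sum at most $1$.
If these were all the coefficients, we would get $(\alpha+C_0F)^2\leq C_0$, whereas $(\alpha+C_0F)^2>2C_0$.
So $\gamma v_i=F$ for some $i$.

The elements $\gamma$ sending some $v_i$ to $F$ lie in finitely many cosets of $\{g_u\}$.
Thus $\gamma=g_u\gamma'$ with $\gamma'$ in a fixed finite set, and
\[
g_{-u}\alpha=aF+\beta_0,\qquad\beta_0\text{ nef},\quad\|\beta_0\|\leq C,\quad\beta_0\cdot F=1.
\]
Now $\alpha^2=2a+\beta_0^2\geq2a$, so $M(g_{-u}\alpha)\leq C(1+\alpha^2)$.

For $\alpha$ as in the statement, apply this to a rescaling of $\alpha+\varepsilon H$ with $\varepsilon$ small.
Since $M(g_{-u}\alpha)\leq M(g_{-u}(\alpha+\varepsilon H))$, we get $\|g_{-u}\alpha\|\leq Cb$.
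The remaining claims follow from \eqref{eqn:transvection} and $b\leq CM(\alpha)$.
\end{proof}

\begin{proposition}[Descent]\label{prop:descent}
There are constants $R,C$ and a subset $\cG\subset\Gamma$, the union of a finite set and finitely many groups $\{g_u:u\in L_F\}$, with the following property.
Every $\alpha\in\bigcup_i\Gamma v_i$ with $M(\alpha)>R$ can be written as $\alpha=g\beta$ with $g\in\cG$ and
\[
M(\beta)\leq\tfrac12M(\alpha),\qquad\|g\|\,M(\beta)\leq CM(\alpha).
\]
\end{proposition}

\begin{proof}
Among nef classes of mass one, choose a neighborhood $O_z$ of each null class $z$.
If $z$ is irrational, Lemma~\ref{lem:irrational} provides $\gamma$ and $O_z$ with $M(\gamma^{-1}\alpha)<\frac12$ on $O_z$.
If $z$ is proportional to a cusp $F$, let $O_z=\{\alpha\cdot F<\varepsilon_F\}$ with $\varepsilon_F$ small.
Finitely many $O_z$ cover the compact set of null classes of mass one.

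A class $\alpha\in\Gamma v_i$ has $\alpha^2\leq C_0$.
So if $M(\alpha)$ is large, $\alpha/M(\alpha)$ lies in one of these $O_z$.
For irrational $z$, take $g=\gamma$.
For a cusp, $\alpha\neq F$ because its mass is large, so $b=\alpha\cdot F\geq1$ and Lemma~\ref{lem:cusp} applies.
It gives $M(\beta)\leq Cb\leq C\varepsilon_FM(\alpha)\leq\frac12M(\alpha)$ and $(1+|u|^2)M(\beta)\leq CM(\alpha)$.
\end{proof}

\subsection{The boundary}\label{ssec:boundary}

\subsubsection{Definition}
Set
\[
\bdy=\{\text{irrational null nef classes in }N\}\ \sqcup\ \coprod_{F\text{ cusp}}\R_{>0}F\times\bP(V_F).
\]
Each point $p$ has a class $[p]\in N$.
For a cusp $F$, define $d_F(p)\in\bP(N/\R F)$ to be $[u]$ if $p=(tF,[u])$, and the line spanned by $[p]$ otherwise.
Give $\bdy$ the coarsest topology making $p\mapsto[p]$ and all the $d_F$ continuous.
It is metrizable.
Under the hypotheses of \cite{FT} one has $V_F=F^\perp/\R F$, and this is the space defined there.

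\subsubsection{Approaching a cusp}
Suppose null nef classes $\alpha_n\notin\R F$ converge to $F$.
Write $\alpha_n=g_{u_n}\beta_n$ as in Lemma~\ref{lem:cusp}, with $b_n=\alpha_n\cdot F\to0$.
Since $b_n|u_n|^2$ is bounded, $b_n|u_n|\to0$.
Then \eqref{eqn:cusp} gives
\begin{equation}\label{eqn:approach}
\tfrac12b_n|u_n|^2\to1,\qquad|u_n|\to\infty,\qquad
\operatorname{dist}\big(\alpha_n\bmod\R F,\,[u_n]\big)\to0,
\end{equation}
the distance being taken in $\bP(N/\R F)$.
All limiting directions therefore lie in $\bP(V_F)$, so the slice $M=1$ of $\bdy$ is compact.
Also, cusps with $V_F=0$, which contribute nothing to $\bdy$, are isolated among null nef rays.

Finally, if $\alpha$ is irrational and $u\in L_F\setminus0$, then rescalings of $g_{nu}\alpha$ converge to $(F,[u])$.
So the irrational classes are dense in $\bdy$ whenever there is one.

\section{Fibrations, currents and heights}\label{sec:fibrations}

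\subsubsection*{Outline of section}
We put currents and heights in a common Banach space framework.
The main result is Theorem~\ref{thm:parabolic}, the asymptotics in operator norm of the stabilizer of a cusp.

\subsection{Lifts of classes}

\subsubsection{Setup}
Let $\cH(X)$ be the space of functions on $X(\Qbar)$ that differ by a bounded function from a real combination of Weil heights.
Let $E$ stand for either $\cZ(X)$ or $\cH(X)$.
Taking classes gives an exact sequence of $\Gamma$-modules
\[
0\to E_0\to E\xrightarrow{e\mapsto[e]}N\to0.
\]
Here $E_0$ is $C^0(X)/\R$ with the oscillation norm, or the bounded functions on $X(\Qbar)$ with the supremum norm.
In both cases $\Gamma$ acts isometrically on $E_0$.

Fix a linear section $A\colon N\to E$, given by smooth forms in the case of currents.
Put $\Phi(e)=e-A[e]$ and $\|e\|=\|[e]\|+\|\Phi(e)\|$.
Then $E$ is a Banach space, each $\gamma\in\Gamma$ is a bounded operator, and
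\begin{equation}\label{eqn:cocycle}
\Phi(\gamma e)=\gamma\Phi(e)+\Phi(\gamma A[e]).
\end{equation}
Positive currents, or non-negative heights, form a closed invariant convex cone.
We call its elements \emph{positive}.

\subsubsection{Semiample lifts}\label{sssec:lifts}
By (B), an integral nef class $v$ has a positive lift $\tilde v\in E$.
To obtain it, pull back the Fubini--Study form, or the standard height, by the morphism attached to a large multiple $mv$, and divide by $m$.
The orbit of $\tilde v$ under the stabilizer of $v$ is finite.
Indeed, the stabilizer is finite if $v^2>0$, and for a cusp $F$ the lift $\tilde F$ is fixed by every $g_u$.

\subsection{Parabolic asymptotics}

\subsubsection{Setup}
Fix a cusp $F$ with fibration $\pi\colon X\to B$.
Let $E_1\subset E_2\subset E$ be the preimages of $\R F$ and of $V_F+\R F$.
The $g_u$ are uniformly bounded on $E_1=\R\tilde F\oplus E_0$.

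\begin{lemma}[Uniform averages]\label{lem:ergodic}
Let $p\colon Z\to T$ be a continuous map of compact Hausdorff spaces, $g$ a homeomorphism of $Z$ with $p\circ g=p$, and $f\in C^0(Z)$.
Suppose that on each fiber the Birkhoff averages of $f$ converge uniformly to a constant.
Then they converge uniformly on $Z$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and a fiber, with constant $c$.
For some $n$, the $n$-th average is within $\varepsilon$ of $c$ on this fiber, hence on $p^{-1}(O)$ for a neighborhood $O$ of its image.
The set $p^{-1}(O)$ is invariant.
Cutting sums into blocks of length $n$ shows that all sufficiently long averages are within $2\varepsilon$ of $c$ on it.
Finitely many such sets cover $Z$, so the averages are uniformly Cauchy.
\end{proof}

\begin{proposition}[Linear growth]\label{prop:linear}
For $u\in L_F$ and $e\in E_2$, the sequence $\frac1n g_u^ne$ converges in $E$ to an element of $E_1$ fixed by all $g_w$, $w\in L_F$.
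\end{proposition}

\begin{proof}
Put $g=g_u$.
The claim is linear in $e$ and clear on $E_1$.
So it suffices to treat one lift of the class of a line bundle $\cL$, where this class is a multiple of some $w\in L_F$.
By \eqref{eqn:transvection}, after replacing $\cL$ by a power, there is an isomorphism
\begin{equation}\label{eqn:iso}
g_*\cL\cong\cL\otimes\pi^*\mathcal O_B(k)
\end{equation}
for some $k\in\Z$.
The bundle $\cL$ is numerically trivial on every geometric fiber of $\pi$.
Indeed, $g_{nw}H$ restricts there to $H+n(H\cdot F)w$, which is therefore ample for all $n\in\Z$.

For currents, put a smooth metric on $\cL$ and let $e$ be its curvature.
For heights, choose a number field over which the data are defined.
Put on $\cL$ the metrics of an integral model and smooth metrics at infinity, and let $e$ be the associated height.
In both cases $ge=e+c\tilde F+f$ with $c\in\R$ and $f\in E_0$, so
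\[
g^ne=e+nc\tilde F+\sum_{j=0}^{n-1}f\circ g^{-j}.
\]
For currents, $f$ is a multiple of the logarithm of the norm of \eqref{eqn:iso}.
For heights, $f(x)$ is a weighted sum over places of the analogous local functions, averaged over the Galois conjugates of $x$.
These functions are continuous on the complex or Berkovich analytification $X^{an}$, and vanish at all but finitely many places.
It is thus enough to work at one place, and to check that the local function, still called $f$, satisfies the hypothesis of Lemma~\ref{lem:ergodic} for $X^{an}\to B^{an}$.
The limit is then constant on fibers, and so fixed by all $g_w$.

Fix $t\in B^{an}$, a complete algebraically closed extension $K$ of its residue field, and the fiber $Y$ over $K$.
The image of $Y(K)$ is dense in the analytic fiber, so we may argue on $K$-points.
Choose $m$ such that $g^m$ preserves each irreducible component $Y_i$ of $Y$, and a resolution $Y_i'$ of $Y_i$ to which $g^m$ lifts.
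A power of $\cL$ is algebraically trivial on $Y_i'$.
An algebraically trivial bundle on a smooth projective $K$-variety carries N\'eron's canonical metric, which is locally bounded, well defined up to a constant factor, and compatible with pullbacks \cite[\S9.5]{BG}.
In particular the isomorphism $g^m_*\cL\cong\cL$ on $Y_i'$ multiplies the canonical metric by a constant.
Comparing it with our metric, we find a bounded function $\varphi$ on $Y_i'(K)$ with
\[
\sum_{j=0}^{m-1}f\circ g^{-j}=\text{const}+\varphi\circ g^{-m}-\varphi.
\]
So the averages of $f$ converge uniformly on $Y_i(K)$ to a constant.
The constants of two components that meet are equal, and $Y$ is connected.
\end{proof}

\begin{theorem}[Large parabolic automorphisms]\label{thm:parabolic}
There is a bilinear map $\eta_F\colon V_F\times V_F\to E_1$ such that, as $u\to\infty$ in $L_F$ and uniformly for $\|e\|\leq1$,
\[
g_ue=\tfrac12([e]\cdot F)\,\eta_F(u,u)+o(|u|^2).
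\]
In particular $\eta_F(u,u)$ has class $|u|^2F$, and $g_u$ has norm at most $C(1+|u|^2)$ on $E$.
\end{theorem}

\begin{proof}
The limit in Proposition~\ref{prop:linear} is linear in $e$ and vanishes on $E_1$.
So it depends only on $u$ and on $w=[e]\bmod\R F\in V_F$, and we call it $\eta_F(u,w)$.
Expand $u=\sum n_iu_i$ in a basis of $L_F$ and apply the factors $g_{u_i}^{n_i}$ to $e\in E_2$ in turn.
Each adds $n_i\eta_F(u_i,w)$, which the other factors fix, and an error in $E_1$ of size $o(|u|)$, which they increase by a bounded factor.
It follows that $\eta_F$ is additive in $u$, so it extends bilinearly, and that
\begin{equation}\label{eqn:firstorder}
g_ue=e+\eta_F(u,w)+o(|u|)\qquad\text{for }e\in E_2.
\end{equation}
This is uniform for bounded $e$, because $E_2/E_1$ is finite-dimensional.

Now let $e\in E$ with $\|e\|\leq1$, and put $c=[e]\cdot F$ and $m=\lceil|u|\rceil$.
Choose $s_k\in L_F$ within bounded distance of $ku/m$, with $s_0=0$ and $s_m=u$.
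The increments $w_k=s_k-s_{k-1}$ lie in a fixed finite set.
The elements $g_{w_k}e-e$ belong to $E_2$, are bounded, and have class $cw_k$ modulo $F$.
By \eqref{eqn:firstorder},
\[
g_ue-e=\sum_{k=1}^mg_{s_{k-1}}(g_{w_k}e-e)=c\sum_{k=1}^m\eta_F(s_{k-1},w_k)+o(m^2).
\]
Replacing $s_{k-1}$ by $\frac{k-1}mu$ costs $O(m)$ in total.
Summation by parts gives $\sum_k\frac{k-1}mw_k=\frac12u+O(1)$, and the formula follows.
\end{proof}

\section{Boundary currents and heights}\label{sec:construction}

\subsubsection*{Outline of section}
One uniform bound, Proposition~\ref{prop:bounded}, gives the existence and continuity of the canonical lifts.
We apply it to Ricci-flat metrics in \S\ref{ssec:ricci}.

\subsection{Existence of boundary lifts}

\subsubsection{Setup}
Let $\cC\subset E$ be the closed convex cone generated by $\bigcup_i\Gamma\tilde v_i$.
It is invariant, its elements are positive, and every class in $\Gamma\Pi$ has a lift in $\cC$.

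\begin{proposition}[Boundedness]\label{prop:bounded}
There is $C$ such that $\|e\|\leq CM([e])$ for all $e\in\cC$.
\end{proposition}

\begin{proof}
Since $M$ is linear, it suffices to bound $\Phi(e)$ for $e\in\bigcup_i\Gamma\tilde v_i$.
By \S\ref{sssec:lifts}, only finitely many such $e$ have mass at most $R$.
If the mass is larger, write $e=ge'$ using Proposition~\ref{prop:descent}.
By Theorem~\ref{thm:parabolic}, the norms of $g\in\cG$ on $E$ and on $N$ are comparable.
So \eqref{eqn:cocycle} gives
\[
\|\Phi(e)\|\leq\|\Phi(e')\|+C\|g\|M([e'])\leq\|\Phi(e')\|+CM([e]).
\]
The mass is at least halved at each step, so iteration produces a geometric series.
\end{proof}

\begin{proposition}[Cauchy property]\label{prop:cauchy}
If $e_n\in\cC$ and $[e_n]$ tends to an irrational null class $\alpha$, then $e_n$ converges in $E$.
Consequently $\alpha$ has exactly one lift in $\cC$.
\end{proposition}

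\begin{proof}
Given $\varepsilon>0$, choose $\gamma$ with $M(\gamma\alpha)<\varepsilon$ by Lemma~\ref{lem:irrational}.
Then $\|\gamma e_n\|\leq C\varepsilon$ for large $n$, by Proposition~\ref{prop:bounded}.
As $\gamma$ is an isometry of $E_0$, \eqref{eqn:cocycle} gives
\[
\|\Phi(e_n)-\Phi(e_m)\|\leq2C\varepsilon+\big\|\Phi\big(\gamma A([e_n]-[e_m])\big)\big\|.
\]
The last term tends to zero, so $e_n$ is Cauchy.
A lift of $\alpha$ is obtained from lifts of $\alpha+H/n$.
It is unique, since a sequence alternating between two lifts converges.
\end{proof}

\begin{theorem}[Continuous family of lifts]\label{thm:family}
Define $\eta\colon\bdy\to E$ as follows.
For irrational $\alpha$, let $\eta(\alpha)$ be its lift in $\cC$.
Over a cusp, put
\[
\eta(tF,[u])=t\,\frac{\eta_F(u,u)}{|u|^2}.
\]
Then $\eta$ takes values in $\cC$, lifts the class map, and is homogeneous, equivariant and continuous.
If $\bdy$ contains an irrational class, no other lift has the last three properties.
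In the case of currents, $\eta(\alpha)$ is the only closed positive current in an irrational class $\alpha$.
\end{theorem}

\noindent For $E=\cZ(X)$ this is Theorem~\ref{thm:currents}, and for $E=\cH(X)$ it is Theorem~\ref{thm:heights}.

\begin{proof}
For $u\in L_F\setminus0$ and any $e$ with $[e]\cdot F\neq0$, Theorem~\ref{thm:parabolic} gives
\[
\eta(F,[u])=\lim_{n\to\infty}\frac{2\,g_u^ne}{n^2|u|^2\,([e]\cdot F)}.
\]
Such directions are dense in $\bP(V_F)$.
So $\eta$ is equivariant over the cusps, and taking $e=\tilde H$ shows that its values lie in $\cC$.
At irrational classes, equivariance, homogeneity and continuity follow from Proposition~\ref{prop:cauchy}.

\emph{Continuity over a cusp.}
By homogeneity, consider $p_n\to(F,[u])$.
The formula for $\eta$ is continuous on $\R_{>0}F\times\bP(V_F)$, so assume $[p_n]\notin\R F$.
Write $[p_n]=g_{u_n}\beta_n$ as in \eqref{eqn:approach}, so that $[u_n]\to[u]$.
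The element $e_n=g_{-u_n}\eta(p_n)$ lies in $\cC$ and has class $\beta_n$, hence $\|e_n\|\leq Cb_n$.
Theorem~\ref{thm:parabolic} and \eqref{eqn:approach} yield
\[
\eta(p_n)=g_{u_n}e_n=\tfrac12b_n\,\eta_F(u_n,u_n)+o(b_n|u_n|^2)\longrightarrow\frac{\eta_F(u,u)}{|u|^2}.
\]

\emph{Uniqueness.}
Let $\eta'$ be another continuous, homogeneous and equivariant lift.
The function $\delta=\|\eta-\eta'\|$ is $\Gamma$-invariant, since the difference lies in $E_0$.
By compactness of the slice $M=1$ we have $\delta\leq CM$.
So $\delta$ vanishes at irrational classes by Lemma~\ref{lem:irrational}, and these are dense.

Similarly, let $\delta(\alpha)$ be the supremum of $\int_X|\varphi|\,d\!\Vol$ over all $\varphi$ of mean zero such that $dd^c\varphi$ is a difference of two closed positive currents in $\alpha$.
Here $d\!\Vol$ is the invariant Calabi--Yau volume form.
Then $\delta$ is $\Gamma$-invariant, and $\delta\leq CM$ by the $L^1$-compactness of normalized quasi-plurisubharmonic functions.
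Again $\delta(\alpha)=0$ for irrational $\alpha$.
\end{proof}

\subsection{Boundary currents and Ricci-flat metrics}\label{ssec:ricci}

We use the following case of \cite[Thm.~A]{GL}.
Let $\theta$ be a smooth closed semipositive form of positive volume, with $\theta\leq\omega_0$ for a fixed K\"ahler form $\omega_0$.
If $\theta+dd^c\varphi$ is K\"ahler with volume form proportional to $d\!\Vol$, then $\osc\varphi\leq C(X,\omega_0)$.

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
By Lemmas~\ref{lem:irrational} and~\ref{lem:cusp}, a nef class either lies in $\Gamma\Pi$ or is null and irrational.
So it has a lift in $\cC$, which proves (1).

Write an ample class as $\kappa=\gamma\kappa'$ with $\kappa'=\sum c_iv_i\in\Pi$, and put $\theta=\sum c_i\tilde v_i$.
After rescaling, the quoted estimate gives $\|\omega(\kappa')-\theta\|\leq CM(\kappa')$.
Since $\omega(\kappa)=\gamma\,\omega(\kappa')$, we obtain
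\[
\|\omega(\kappa)-\gamma\theta\|\leq CM(\kappa'),\qquad\gamma\theta\in\cC.
\]
Now (2) follows from \eqref{eqn:reduced} and Proposition~\ref{prop:bounded}.
In the situation of (3), we have $M(\kappa')\to0$ by Lemma~\ref{lem:irrational}, and $\gamma\theta\to\eta(\alpha)$ by Proposition~\ref{prop:cauchy}.
\end{proof}

\section{Nef classes without bounded potentials}\label{sec:counter}

\subsubsection*{Outline of section}
A bound on potentials survives specialization of the complex structure, whereas nefness does not.
Theorem~\ref{thm:counter} follows by specializing to surfaces of Picard rank $20$.

\subsection{Specialization}

\subsubsection{Setup}\label{sssec:family}
Let $\Lambda$ be the K3 lattice.
Put $\Lambda_0=\Lambda$ in the unpolarized case, and $\Lambda_0=\ell^\perp$ if $\ell$ is the primitive polarization.
Then $S$ is a ball in the period domain of $\Lambda_0$, and we take it small enough that all data extend past its closure.
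Trivialize the family smoothly and choose K\"ahler forms in the classes $\kappa_t$, depending smoothly on $t$.
Let $\theta_{t,\alpha}$ be the harmonic representative of $\alpha\in\Sigma_t$.

The set $\Sigma_t$ is $\kappa_t$ plus the unit sphere of $\kappa_t^\perp\subset H^{1,1}(X_t,\R)$.
Using orthonormal frames, identify all $\Sigma_t$ with one round sphere $\Sigma$.

Outside countably many analytic hypersurfaces of $S$, the group $\NS(X_t)$ is $0$ or $\Z\ell$.
For such $t$ there are no $(-2)$-curves, so the K\"ahler cone is the positive cone \cite[Ch.~8]{Huy} and all of $\Sigma_t$ is nef.

For $m\geq1$, let $K_m\subset S\times\Sigma$ consist of the pairs $(t,\alpha)$ for which some $\varphi$ satisfies
\[
\theta_{t,\alpha}+dd^c_t\varphi\geq0,\qquad\|\varphi\|_{W^{1,2}}\leq m.
\]
The norm is taken in a fixed Riemannian metric.
Denote by $K_m(t)\subset\Sigma$ the fiber over $t$.

\begin{lemma}[Closedness]\label{lem:closed}
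The set $K_m$ is closed, and every class in $K_m(t)$ is nef on $X_t$.
\end{lemma}

\begin{proof}
Let $(t_n,\alpha_n)\to(t,\alpha)$, with potentials $\varphi_n$.
A subsequence of $\varphi_n$ converges weakly in $W^{1,2}$ to some $\varphi$ of norm at most $m$.
The complex structures and the forms $\theta_{t_n,\alpha_n}$ converge smoothly, so the currents converge to $\theta_{t,\alpha}+dd^c_t\varphi$.
This limit is positive.
To see it, test against $i\xi_n\wedge\bar\xi_n$, where $\xi_n$ is the $(1,0)$-part on $X_{t_n}$ of an arbitrary fixed smooth $1$-form.

Suppose the current had a positive generic Lelong number $\nu$ along a curve, given locally by $z=0$.
Then $\varphi\leq\nu\log|z|+C$ near a general point of the curve.
But $\varphi$ is in $W^{1,2}$ on almost every transverse disc, where Trudinger's inequality makes $e^{-p\varphi}$ integrable for all $p$.
This is a contradiction.
By Siu's theorem the sets where the Lelong number is at least $c>0$ are therefore finite, and $\alpha$ is nef by \cite[Cor.~6.4]{Dem}.
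\end{proof}

\begin{lemma}[Picard rank $20$]\label{lem:twenty}
If $X_t$ has Picard rank $20$, the nef classes have measure zero in $\Sigma_t$.
\end{lemma}

\begin{proof}
Here $H^{1,1}(X_t,\R)=\NS(X_t)_\R$, and $\Sigma_t$ is the boundary of the hyperbolic $19$-space of positive classes of square one.
The isometries of $\NS(X_t)$ preserving the positive cone form a lattice acting on this space.
The group $\NS(X_t)$ contains a hyperbolic plane \cite[Cor.~14.3.8]{Huy}, hence a class $\delta$ with $\delta^2=-2$.

The geodesic flow on the quotient is ergodic, and asymptotic rays have the same limit set.
So for almost every $\alpha\in\Sigma_t$, the ray from $\kappa_t$ to $\alpha$ is dense in the unit tangent bundle of the quotient.
Such a ray crosses a translate of the wall $\delta^\perp$.
If $\alpha$ were nef, the ray would consist of K\"ahler classes, and these are orthogonal to no $(-2)$-class of $\NS(X_t)$.
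\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Since $K_m$ is closed and $\Sigma$ is compact, the measure of $K_m(t)$ is an upper semicontinuous function of $t$.
Its zero set is thus a $G_\delta$.
By the two lemmas, it contains every $t$ of Picard rank $20$.
These parameters are dense, since rational positive $2$-planes are dense among the positive $2$-planes of $\Lambda_0\otimes\R$.

Intersect these dense $G_\delta$ sets over all $m$, and remove the hypersurfaces of \S\ref{sssec:family}.
By Baire's theorem the result is still a dense $G_\delta$.
For $t$ in it, all of $\Sigma_t$ is nef, and each $K_m(t)$ is closed of measure zero, hence nowhere dense.
The classes with $W^{1,2}$ potentials form the union of the $K_m(t)$.
\end{proof}

\section{Diophantine classes}\label{sec:dioph}

\subsubsection*{Outline of section}
In \S\ref{ssec:effective} we bound the geometry of a Ricci-flat K3 metric by its periods.
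In \S\ref{ssec:geodesic} we integrate the variation of Ricci-flat metrics along a geodesic of K\"ahler classes, and prove Theorem~\ref{thm:dioph}.

\subsection{Effective bounds from periods}\label{ssec:effective}

\subsubsection{Setup}
Let $g$ be a hyperk\"ahler metric on the K3 manifold, with complex structures $I_1,I_2,I_3$.
Normalize it so that the three K\"ahler classes have square $1$, and let $W\subset\Lambda_\R$ be their span.
Write $v_+$ for the projection of $v$ to $W$ and $|v_+|^2=v_+^2$.
The \emph{majorant} $\|v\|_W^2=2v_+^2-v^2$ is a Euclidean norm in which $\Lambda$ has covolume one.
Let $D$ be the diameter, which is bounded below by Bishop's inequality, and put
\[
\sigma=\min\Big(1,\ \inf_{v\in\Delta}|v_+|\Big).
\]
By the Torelli theorem, isometry classes of such metrics correspond to $O(\Lambda)$-orbits of positive $3$-planes orthogonal to no $(-2)$-class, and the metric varies continuously with $W$ \cite[\S12.K]{Bes}.
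All constants in this subsection are absolute.

\begin{theorem}[Polynomial bounds]\label{thm:effective}
There are $C,\lambda$ such that $D+\sup|\Rm|\leq C\sigma^{-\lambda}$.
\end{theorem}

We first bound the diameter, and then show that the metric is not collapsed at scales below a negative power of $D$.

\begin{lemma}[Comparison of diameters]\label{lem:diam}
If $\omega,\omega'$ are Ricci-flat K\"ahler forms of square $1$ on the same K3 surface, then $D(\omega')^2\leq C\,([\omega]\cdot[\omega'])\,D(\omega)^2$.
\end{lemma}

\begin{proof}
The two metrics have the same volume form.
Let $f$ be the $\omega'$-distance from one end of a diameter of $\omega'$.
By Bishop--Gromov, the balls of radius $D(\omega')/4$ about both ends have volume bounded below.
So the variance of $f$ is at least $cD(\omega')^2$.
On the other hand $|df|^2_\omega\leq C\operatorname{tr}_\omega\omega'$, and this trace integrates to a multiple of $[\omega]\cdot[\omega']$.
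Conclude by the Li--Yau bound $\lambda_1(\omega)\geq cD(\omega)^{-2}$.
\end{proof}

\begin{proposition}[Diameter bound]\label{prop:diam}
We have $D^2\leq C\sigma^{-63}$.
\end{proposition}

\begin{proof}
As $\Lambda$ is even and $\|v\|_W^2\geq|v^2|$, every nonzero $v\in\Lambda$ has $\|v\|_W\geq\sigma$.
A Minkowski-reduced basis for $\|\cdot\|_W$ is therefore almost orthogonal, with lengths between $\sigma$ and $C\sigma^{-21}$.
By Siegel's reduction theory \cite{Sie}, an indefinite lattice has only finitely many Gram matrices in bases that are reduced for some majorant.
So after applying an element of $O(\Lambda)$, the norm $\|\cdot\|_W$ is within a factor $C\sigma^{-21}$ of $\|\cdot\|_{W_0}$, where $W_0$ belongs to a fixed metric.

By the Cartan decomposition, there are an orthonormal basis $w_1,w_2,w_3$ of $W_0$ and orthogonal vectors $n_1,n_2,n_3\in W_0^\perp$ of square $-1$ such that $W$ is spanned by
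\[
w_i'=\cosh(t_i)\,w_i+\sinh(t_i)\,n_i,\qquad e^{|t_i|}\leq C\sigma^{-21}.
\]
Pass from $W_0$ to $W$ by replacing $w_i$ with $w_i'$, one index at a time.
Each step leaves a $2$-plane unchanged.
By continuity of $D$, we may move the whole configuration by a small generic element of $O(\Lambda_\R)$, so that these three $2$-planes are orthogonal to no lattice vector.
Each is then the period of a K3 surface without curves, on which $w_i$ and $w_i'$ are both K\"ahler, up to a common sign.
Apply Lemma~\ref{lem:diam} three times, with $w_i\cdot w_i'=\cosh t_i$.
\end{proof}

The next statement is scale invariant.
Put $\cV(x,r)=r^{-4}\Vol B(x,r)$, which is non-increasing in $r$.

\begin{proposition}[Decay of small volume ratios]\label{prop:gap}
There are $\varepsilon>0$ and $K>1$ such that, for every hyperk\"ahler K3 metric, $\cV(x,r)\leq\varepsilon$ implies $\cV(x,Kr)\leq\frac12\cV(x,r)$.
\end{proposition}

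\begin{proof}
Suppose not, and take counterexamples $(g_j,x_j,r_j)$ with $\varepsilon=1/j$ and $K=j$.
The energy $\int|\Rm|^2$ is a topological constant.
Divide $[r_j,jr_j]$ into many intervals, each with a large ratio of endpoints.
On one of them, both the drop of $\log\cV$ and the energy of the corresponding annulus are small.
After rescaling, with $d_j$ the distance from $x_j$, there are thus $R_j\to\infty$ such that
\[
\cV(x_j,1)\to0,\qquad\frac{\cV(x_j,R_j)}{\cV(x_j,1/R_j)}\to1,\qquad\int_{1/R_j<d_j<R_j}|\Rm|^2\to0.
\]

\emph{Step 1: the annulus is locally a flat cone.}
Cheeger and Tian \cite[Thm.~0.8]{CT} prove that on a Ricci-flat $4$-manifold, small energy on $B(y,r)$ implies $|\Rm|\leq Cr^{-2}$ on $B(y,r/2)$, with no assumption on volume.
So the curvature is bounded on $\{1/10\leq d_j\leq10\}$.

By Laplacian comparison, $\mu_j=8-\Delta(d_j^2)$ is a positive measure.
Put $V_j(r)=\Vol B(x_j,r)$.
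For a cutoff function $\chi$,
\[
\int\chi(d_j)\,d\mu_j=\int\big(8\chi(r)+2r\chi'(r)\big)\,dV_j(r).
\]
The right side vanishes when $V_j(r)$ is replaced by $r^4$, and $V_j(r)/V_j(1)\to r^4$ locally uniformly.
Hence $\mu_j(B(x_j,10))=o(V_j(1))$.

Take any points $y_j$ with $1/2\leq d_j(y_j)\leq2$.
Pull everything back by the exponential map at $y_j$ to a tangent ball of fixed small radius $3\rho$.
On the ball of radius $\rho$, this map has multiplicity at most $C/\Vol B(y_j,\rho)$ by the path-lifting argument of \cite[\S4]{CGT}.
This is at most $C/V_j(1)$ by Bishop--Gromov.
So the pulled-back measures $\mu_j$ tend to zero on that ball.

Along a subsequence, the pulled-back metrics converge smoothly to a Ricci-flat metric $g$, and $d_j^2/2$ converges uniformly to a function $f$ with $\Delta f=4$.
The convergence is locally strong in $W^{1,2}$, since the Laplacians are bounded as measures.
Thus $|\nabla f|^2=2f$.
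Bochner's formula gives $|\nabla^2f|^2=4$, so $\nabla^2f=g$.
The curvature then annihilates $\nabla f\neq0$, and a Ricci-flat $4$-manifold with this property is flat.

\emph{Step 2: an almost round hypersurface.}
Let $f_j(y)$ be the average of $(d_j^2/2)\circ\exp_y$ against a fixed smooth radial kernel supported in a small ball.
In a flat limit as above, this averaging changes $f$ by a universal constant, which we subtract from $f_j$.
Since the $y_j$ were arbitrary, on $\{1/2\leq d_j\leq2\}$ we have $f_j-d_j^2/2\to0$ and $|\nabla f_j|-d_j\to0$.
Also $\nabla^2f_j-g_j$ and $\Rm$ tend to zero there, with all covariant derivatives.

Let $Y_j$ be a component of the level set $f_j=1/2$ in this annulus.
It is a closed hypersurface whose unit normal $\nu=\nabla f_j/|\nabla f_j|$ satisfies $\nabla_w\nu=w+o(1)$ for unit tangent vectors $w$.
It has a collar of definite width inside $B(x_j,2)$, so $\Vol Y_j\to0$.
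Its sectional curvature tends to $1$.
The frame $e_i=I_i\nu$ satisfies, up to $o(1)$, the structure equations of the frame $(I_ix)$ on the unit sphere $S^3\subset\C^2$.
By Klingenberg's injectivity radius estimate, the universal covers $\tilde Y_j$ with their frames converge smoothly to $S^3$ with this frame.
In particular the order of $G_j=\pi_1(Y_j)$ tends to infinity.

The span of the first four nonconstant eigenfunctions on $\tilde Y_j$ is $G_j$-invariant, and converges smoothly to the space of linear functions on $S^3$.
Normalizing the resulting map to $\R^4$ gives a diffeomorphism $\tilde Y_j\to S^3$, equivariant for an embedding $G_j\subset O(4)$.
It can be chosen to take the frame uniformly close to $(I_ix)$.
As $G_j$ preserves the frame, it lies in $SO(4)$, and its image in the group $SO(3)$ of rotations of $(I_1,I_2,I_3)$ is contained in a small neighborhood of the identity.
This image is a subgroup, so it is trivial.
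Hence $G_j\subset SU(2)$ and $Y_j\cong S^3/G_j$.
Moreover, the field of $I_1$-complex tangencies, spanned by $e_2$ and $e_3$, is homotopic to the standard one.

\emph{Step 3: a topological contradiction.}
The hypersurface $Y_j$ separates the K3 manifold.
Let $U$ be the side for which $\nu$ points outward.
For a compact almost complex $4$-manifold with $c_1=0$, the number $2\chi+3\sign$ depends only on the oriented boundary and the homotopy class of its field of complex tangencies \cite[\S4]{Gom}.
Compare $U$ with a neighborhood of the exceptional set in the minimal resolution of $\C^2/G_j$.
If this set has $k_j$ curves, then
\[
2\chi(U)+3\sign(U)=2(k_j+1)-3k_j=2-k_j.
\]
Since $Y_j$ is a rational homology sphere, Mayer--Vietoris gives $b_1(U)=b_3(U)=0$ and $b_2(U)\leq22$.
So $k_j$ is bounded.
By the ADE classification $|G_j|$ is bounded too, contradicting Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
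For $r\leq D$ we have $\cV(x,r)\geq cD^{-4}$.
If $\cV(x,r)\leq\varepsilon$ and $K^mr\leq D$, then Proposition~\ref{prop:gap} gives $cD^{-4}\leq2^{-m}\varepsilon$.
So there are $c,a>0$ such that
\begin{equation}\label{eqn:noncollapsed}
\cV(x,r)>\varepsilon\qquad\text{for all }x\text{ and all }r\leq cD^{-a}.
\end{equation}
By Proposition~\ref{prop:diam}, it remains to show that $Q:=\sup|\Rm|\leq C(D^{2a}+\sigma^{-1})$.

Otherwise there are metrics $g_j$ with $Q_j\geq j(D_j^{2a}+\sigma_j^{-1})$.
Base the metrics $Q_jg_j$ at points of maximal curvature.
By \eqref{eqn:noncollapsed} they subconverge smoothly to a complete non-flat hyperk\"ahler $4$-manifold with finite energy and Euclidean volume growth.
Such a manifold is ALE \cite{BKN}, and so is diffeomorphic to the minimal resolution of $\C^2/G$ with $1\neq G\subset SU(2)$ \cite{Kro}.
It thus contains an embedded sphere of self-intersection $-2$.
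For large $j$ this gives such a sphere in the K3 manifold, with $g_j$-area at most $C/Q_j$.
Hence $\sigma_j\leq C/Q_j$, a contradiction.
\end{proof}

\subsection{Potentials along a geodesic}\label{ssec:geodesic}

\subsubsection{Setup}
Let $\alpha$ be a null nef class on a K3 surface and $\kappa$ a K\"ahler class with $\kappa^2=1$.
Scale $\alpha$ so that $\alpha\cdot\kappa=\frac12$, and $\Omega$ so that $(\operatorname{Re}\Omega)^2=1$.
The class $\beta=\kappa-\alpha$ is null.
For $s\geq0$, the class
\[
e^s\alpha+e^{-s}\beta=2\sinh(s)\,\alpha+e^{-s}\kappa
\]
is K\"ahler and has square $1$.
Let $\omega_s$ be its Ricci-flat metric, which depends smoothly on $s$.
Denote by $\sigma(s)$ and $\|\cdot\|_s$ the associated quantities from \S\ref{ssec:effective}.
The form $\ddot\omega_s-\omega_s$ is exact, so it equals $dd^c\psi_s$ with $\psi_s$ of mean zero.

\begin{lemma}[Variation of potentials]\label{lem:psi}
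There are absolute constants $C$ and $\lambda'>0$ such that $\osc\psi_s\leq C\sigma(s)^{-\lambda'}$.
\end{lemma}

\begin{proof}
The volume form $\omega_s^2$ does not depend on $s$.
Differentiating gives
\[
\dot\omega_s\wedge\omega_s=0,\qquad dd^c\psi_s\wedge\omega_s=-\dot\omega_s^2-\omega_s^2.
\]
So $\dot\omega_s$ is a harmonic anti-self-dual form with $\int\dot\omega_s^2=-1$, and $|\Delta\psi_s|\leq C(1+|\dot\omega_s|^2)$.
Put $r=(\sup|\Rm|+D^{-2})^{-1/2}$.
The Weitzenb\"ock formula gives $\Delta|\dot\omega_s|\geq-Cr^{-2}|\dot\omega_s|$.
The mean value inequality on balls of radius $r$, whose volume is at least $c(r/D)^4$, yields $|\dot\omega_s|^2\leq C(D/r)^4$.

The Green function of $\omega_s$ is bounded below by $-CD^2$ \cite[Thm.~3.2]{BM}.
So $\osc\psi_s\leq CD^2\sup|\Delta\psi_s|$, and Theorem~\ref{thm:effective} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dioph}]
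Put $\varepsilon=\varepsilon_0=1/(2\lambda')$.

\emph{Continuous potentials.}
Suppose $\alpha$ is $\varepsilon$-Diophantine.
Let $v\in\Delta$ have $|v_+|\leq e^{-\varepsilon s}$ at time $s$.
Then $\|v\|_s\leq2$, so
\[
\|v\|_0\leq2e^s,\qquad|v\cdot\alpha|\leq2\|\alpha\|_s\leq Ce^{-s},\qquad|v\cdot\Omega|\leq e^{-\varepsilon s}.
\]
Thus \eqref{eqn:dioph} is bounded at $v$ independently of $s$, and $v$ belongs to a fixed finite set.
Each member of that set occurs only for bounded $s$, since $v\cdot\alpha$ and $v\cdot\Omega$ do not both vanish.
Therefore $\sigma(s)\geq e^{-\varepsilon s}$ for large $s$, and $\osc\psi_s\leq Ce^{s/2}$.

The forms $\theta_s=\frac12e^{-s}(\omega_s+\dot\omega_s)$ represent $\alpha$ and satisfy $\dot\theta_s=\frac12e^{-s}dd^c\psi_s$.
Hence their potentials converge uniformly, and the limit current $\theta_\infty\in\alpha$ has continuous potentials.
Since $\frac d{ds}(e^s\omega_s)=2e^{2s}\theta_s$, we have
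\[
e^{-s}\omega_s=e^{-2s}\omega_0+\int_0^s2e^{2(\tau-s)}\theta_\tau\,d\tau\longrightarrow\theta_\infty.
\]
So $\theta_\infty$ is positive.

\emph{Full measure.}
By \S\ref{sssec:family}, all of $\Sigma_t$ is nef for almost every $t$.
For each $v\in\Delta$, the function \eqref{eqn:dioph} vanishes only on a null subset of $S\times\Sigma$.
Fix an integer $m$, and let $Z_v\subset S\times\Sigma$ be the set where it is at most $m$.
By Borel--Cantelli, it suffices to show that the measures of the $Z_v$ are summable.
Constants may now depend on $m$ and on the family.

Choose the forms $\Omega_t$ holomorphically in $t$.
The functions $t\mapsto w\cdot\Omega_t$, for unit vectors $w\in\Lambda_0\otimes\R$, form a compact family with no critical zeros.
Since $v^2\leq0$, the projection of $v$ to $\Lambda_0\otimes\R$ has norm comparable to $\|v\|$.
So the $t$ with $|v\cdot\Omega_t|\leq m\|v\|^{-\varepsilon}$ have measure $O(\|v\|^{-2-2\varepsilon})$.

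For such $t$, write the $(1,1)$-part of $v$ as $a\kappa_t+w$ with $w\perp\kappa_t$, and put $|w|^2=-w^2$.
Then $a^2-|w|^2=O(1)$.
So for large $v$, both $|a|$ and $|w|$ are comparable to $\|v\|$, and they differ by $O(1/\|v\|)$.
For $\alpha=\kappa_t+n\in\Sigma_t$ we have $v\cdot\alpha=a+w\cdot n$.
The condition $|v\cdot\alpha|\leq m/\|v\|$ thus confines $n$ to within angle $O(1/\|v\|)$ of $\pm w/|w|$.
As $\dim\Sigma=18$, the measure of $Z_v$ is $O(\|v\|^{-20-2\varepsilon})$.

Finally, $\Delta$ has $O(R^{20+\varepsilon})$ elements of norm at most $R$.
To see this, split a hyperbolic plane off $\Lambda$, so that $v=(x,y,v')$ and $v^2=2xy+v'^2$.
If $xy\neq0$, each of the $O(R^{20})$ vectors $v'$ allows $O(R^\varepsilon)$ pairs $(x,y)$, by the divisor bound.
If $xy=0$, there are $O(R^{19})$ choices of $v'$ and $O(R)$ pairs.
Summing over dyadic values of $R$ finishes the proof.
\end{proof}

\end{document}
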